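\documentclass[11pt]{amsart}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\diam}{diam}

\title[Extension of quasimorphisms on mapping class groups]
{Extension of quasimorphisms and bounded cohomology of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homogeneous quasimorphism on the mapping class group of a
subsurface extends to the mapping class group of the ambient surface if and
only if it takes equal values on elements which become conjugate there.
It follows that the stabilisation maps are surjective in second bounded
cohomology and do not distort the stable commutator length. For braid groups
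we find extensions whose defect is linear in the number of strands. This
determines the order of decay of the stable commutator length of every fixed
element in the braid groups and the hyperelliptic mapping class groups.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Endo and Kotschick~\cite{EK}, the mapping class group
$\Gamma_g$ of a closed surface of genus $g\geq 2$ is not uniformly perfect,
and the map $H^2_b(\Gamma_g)\to H^2(\Gamma_g)$ has a non-trivial kernel.
This kernel is the space of homogeneous quasimorphisms on $\Gamma_g$, and
Bestvina and Fujiwara~\cite{BF} showed that it is infinite-dimensional.
In this paper we determine how it is assembled from the mapping class groups
of subsurfaces. We show that conjugacy is the only obstruction to extending
a homogeneous quasimorphism from a subsurface, or from a collection of
subsurfaces, to the whole mapping class group (Theorem~\ref{t:main}).

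In particular, every homogeneous quasimorphism on the mapping class group
$\Gamma_h^1$ of genus $h$ with one boundary component extends to $\Gamma_g$
as soon as $g\geq 2h$, and this range is optimal. Thus, for $h\geq 4$, the
restriction map $H^2_b(\Gamma_g)\to H^2_b(\Gamma^1_h)$ is surjective in this
range. Moreover, the stable commutator length of an element of $\Gamma_h^1$
is the same, up to a factor independent of the element, whether it is computed
in $\Gamma^1_h$ or in $\Gamma_g$.

We shall also prove a quantitative form of the extension theorem
(Theorem~\ref{t:linear}). The lower bound for the stable commutator length of
a Dehn twist found in~\cite{EK,Kor} is of order $1/g$, and this is the true
order for a fixed twist, see~\cite{K,CMS}. We show that in the hyperelliptic
mapping class groups this is the behaviour of all elements: the stable
commutator length of a fixed braid either vanishes or is of order exactly $1/g$.

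The closest earlier work is that of Bestvina, Bromberg and
Fujiwara~\cite{BBF2}. They characterised the mapping classes of positive stable
commutator length, and showed that the restriction of quasimorphisms to a
subsurface has infinite-dimensional image~\cite[Proposition~4.9]{BBF2}.
They construct particular counting quasimorphisms, whereas here the
quasimorphism on the subsurface is arbitrary. Hull and Osin~\cite{HO}
extended arbitrary quasimorphisms from hyperbolically embedded subgroups; see
also Tao~\cite{T}. Their theorem does not apply to $\Gamma_h^1\subset\Gamma_g$,
which commutes with the mapping class group of the complementary subsurface
and so is not almost malnormal. We do use their idea of summing over all
translates of the subgroup, together with the projection machinery
of~\cite{BBF1,BBFS}. Such a sum can be controlled for quasimorphisms which
vanish on all smaller subsurfaces, and we reduce to this case by induction.

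For the full mapping class groups of closed surfaces we do not obtain the
optimal dependence of the constants on the genus, see Remark~\ref{r:open}.

\section{The main theorems}

This section contains the extension theorem and its quantitative version.
We refer to~\cite{FM} for mapping class groups and to~\cite{C} for
quasimorphisms. We write $Q(G)$ for the space of homogeneous quasimorphisms
on a group $G$, and
$$
D(\varphi)=\sup_{f,f'}\vert\varphi(ff')-\varphi(f)-\varphi(f')\vert
$$
for the defect. Elements of $Q(G)$ are invariant under conjugation and additive
on commuting elements. Homogenising a quasimorphism multiplies its defect by
at most $4$.

Let $F$ be a connected oriented surface of finite type and negative Euler
characteristic, without boundary but possibly with punctures. Its mapping class
group $\Gamma$ preserves the orientation and may permute the punctures.
Curves are simple, closed, essential and non-peripheral, and $t_a$ is the Dehn
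twist along $a$. A \emph{domain} is an isotopy class of connected subsurfaces
bounded by curves, other than a pair of pants (punctures count as holes).
Annuli and $F$ itself are domains. We write $Y\subset Z$ if $Y$ can be isotoped
into $Z$, so that $Z$ contains the annuli around its boundary curves. Finally,
$\Gamma_Y\subset\Gamma$ is the group of mapping classes supported in $Y$.

\begin{thm}\label{t:main}
Let $S_1,\ldots,S_m$ be domains in $F$, and let
$\varphi\colon\Gamma_{S_1}\cup\dots\cup\Gamma_{S_m}\to\R$ be a function whose
restriction to each $\Gamma_{S_i}$ is a homogeneous quasimorphism. Then
$\varphi$ extends to a homogeneous quasimorphism $\Phi$ on $\Gamma$ if and only
if $\varphi(f)=\varphi(f')$ whenever $f$ and $f'$ are conjugate in $\Gamma$.
In this case one can arrange that
\begin{equation}\label{eq:main}
D(\Phi)\leq C_F\, N(\varphi) \ ,
\end{equation}
where $C_F$ depends only on $F$, and $N(\varphi)$ is the maximum of the defects
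of $\varphi$ on the $\Gamma_{S_i}$ and of the numbers
$\vert\varphi(t_a)\vert$ for the curves $a$ in the $S_i$.
\end{thm}

The condition is clearly necessary. For the converse we need some facts about
subsurface projections~\cite{MM}. For a domain $W\neq F$ let $\CC(W)$ be its
curve graph, with the usual modifications for annuli and in complexity one.
It is connected, and we denote its metric by $d$. A multicurve $a$ \emph{cuts}
$W$ if it cannot be isotoped off $W$. It then has a non-empty projection
$\pi_W(a)\subset\CC(W)$. Two domains \emph{overlap} if the boundary of each cuts
the other. There is a constant $\theta_0\geq 1$, independent of $F$, with the
following properties; see~\cite{MM,Be}, and~\cite{Ma}
and~\cite[Section~5.1]{BBF1} for the uniformity.
\begin{itemize}
\item[(a)] If $a$ cuts $W$, then $\diam\pi_W(a)\leq\theta_0$.
\item[(b)] If $V$ and $W$ overlap, $a$ cuts both, and
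$\diam(\pi_W(a)\cup\pi_W(\partial V))>\theta_0$, then
$\diam(\pi_V(a)\cup\pi_V(\partial W))\leq\theta_0$.
\item[(c)] For given $a$ and $b$, only finitely many domains $W$ cut by both
satisfy $\diam(\pi_W(a)\cup\pi_W(b))>\theta_0$.
\end{itemize}

Put $\theta=11\theta_0$, and let $\YY$ be a family of pairwise overlapping
domains. Bestvina, Bromberg, Fujiwara and Sisto~\cite[Theorem~4.1 and its
proof]{BBFS} deduce from (a), (b) and (c) that there are non-empty sets
$p_W(V)\subset\CC(W)$, for $V\neq W$ in $\YY$, which lie in the
$\theta_0$-neighbourhood of $\pi_W(\partial V)$, are equivariant under the
stabiliser of $\YY$, and satisfy
\begin{equation}\label{eq:BBFS}
\diam(p_W(U)\cup p_W(V))>\theta\quad\Longrightarrow\quad p_V(U)=p_V(W)
\end{equation}
for distinct $U,V,W\in\YY$. We choose these sets for one family in each
$\Gamma$-orbit of families and transport them to the others.

For a domain $Y$ let $Q^0(Y)\subset Q(\Gamma_Y)$ consist of those $\psi$ which
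are invariant under conjugation by the stabiliser of $Y$ in $\Gamma$, and vanish
on $\Gamma_Z$ for all domains $Z\subset Y$ different from $Y$. Our first step is
to show that such a $\psi$ comes from the curve graph.

\begin{lem}\label{l:local}
Let $Y\neq F$ be a domain and $\psi\in Q^0(Y)$. There is an antisymmetric
function $q$ on pairs of vertices of $\CC(Y)$, invariant under the stabiliser of
$Y$, such that
\begin{equation}\label{eq:q}
\vert q(u,v)\vert\leq L\,(d(u,v)+1) \ , \qquad
\vert q(u,v)+q(v,w)+q(w,u)\vert\leq L \ ,
\end{equation}
and $\lim_{k\to\infty}q(u,f^ku)/k=\psi(f)$ for all $f\in\Gamma_Y$. Here
$L=\vert\psi(t_a)\vert$ if $Y$ is an annulus with core $a$. Otherwise
$L=C_YD(\psi)$, where $C_Y$ depends only on the homeomorphism type of $Y$.
\end{lem}
\begin{proof}
If $Y$ is an annulus, the vertices of $\CC(Y)$ are arcs across the compactified
annular cover. Their algebraic intersection number $u\cdot v$ is antisymmetric
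and satisfies~\eqref{eq:q} with $L=1$, see~\cite[Section~2.4]{MM}. It is invariant
under the stabiliser of $Y$, because interchanging the two ends of the annulus
reverses both arcs. With the appropriate sign convention $u\cdot t_a^ku-k$ is
bounded, so we can take $q(u,v)=\psi(t_a)\,u\cdot v$.

Now suppose that $Y$ is not an annulus. In the rest of this proof the constants
depend only on the homeomorphism type of $Y$. If $f\in\Gamma_Y$ fixes a vertex of
$\CC(Y)$, then a power of $f$ is a product of commuting elements supported in
smaller domains, and so $\psi(f)=0$. We claim that more generally
\begin{equation}\label{eq:lip}
\vert\psi(f)\vert\leq C\,D(\psi)\,d(u,fu)
\end{equation}
for all $f\in\Gamma_Y$ and all vertices $u$.

The group $\Gamma_Y$ has finitely many orbits of vertices and of edges in
$\CC(Y)$. It is generated by Dehn twists and half twists, each of which fixes a
vertex. Let $V_0$ be a set of representatives for the orbits of vertices, and let
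$u=u_0,\ldots,u_l=fu$ be a geodesic with $l\geq 1$. Write $u_j=g_jv_j$ with
$g_j\in\Gamma_Y$ and $v_j\in V_0$, taking $g_l=fg_0$. Then
$s_j=g_{j-1}^{-1}g_j$ sends $v_j$ to a neighbour of $v_{j-1}$. The elements with
this property form finitely many double cosets of the stabilisers of $v_{j-1}$
and $v_j$. Therefore $s_j$ is a product of at most $C$ elements each of which
fixes some vertex. As $g_0^{-1}fg_0=s_1\cdots s_l$, we obtain~\eqref{eq:lip}.

Choose $R$ so that every orbit of vertices is $R$-dense, and consider the
non-empty sets
$$
P(u,v)=\{f\in\Gamma_Y \ \vert \ d(fu,v)\leq R\} \ .
$$
If $d(fu,f'u)\leq 3R$, then~\eqref{eq:lip} applied to $f^{-1}f'$ gives
\begin{equation}\label{eq:close}
\vert\psi(f)-\psi(f')\vert\leq (3RC+1)D(\psi) \ .
\end{equation}
In particular $\psi$ is bounded on $P(u,v)$. Let $q(u,v)$ be the mean of its
supremum and its infimum there. This is invariant under the stabiliser of $Y$
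because $\psi$ is, and antisymmetric because $P(v,u)=P(u,v)^{-1}$. The first
inequality in~\eqref{eq:q} follows from~\eqref{eq:lip}. For the second, take
$f\in P(u,v)$, $f'\in P(v,w)$ and $f''\in P(u,w)$. Then $d(f'fu,f''u)\leq 3R$, and
we use~\eqref{eq:close}. Finally $f^k\in P(u,f^ku)$, so
$q(u,f^ku)-k\psi(f)$ is bounded.
\end{proof}

Being invariant under the stabiliser of $Y$, the function $q$ induces a function
$q_W$ for every $W$ in the orbit $\Gamma Y$. For non-empty bounded sets
$A,B\subset\CC(W)$ we let $q_W(A,B)$ be the mean of the supremum and the infimum of
$q_W$ on $A\times B$. This is again antisymmetric.

Let $\YY\subset\Gamma Y$ be a family of pairwise overlapping domains. A
\emph{point} of $\YY$ is a pair $x=(X,u)$ with $X\in\YY$ and $u$ a vertex of
$\CC(X)$. We put $p_X(x)=\{u\}$, and $p_W(x)=p_W(X)$ for $W\neq X$. We abbreviate
$\diam(p_W(x)\cup p_W(y))$ to $d_W(x,y)$, and define $d_W(x,V)$ in the same way.
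All the sets $p_W(x)$ have diameter at most $\theta$, and for $V\neq W$ we have
\begin{equation}\label{eq:exact}
d_W(x,V)>\theta\quad\Longrightarrow\quad p_V(x)=p_V(W) \ .
\end{equation}
Indeed, this holds by definition if $X=W$, is vacuous if $X=V$, and
is~\eqref{eq:BBFS} otherwise. Define
\begin{equation}\label{eq:Psi}
\Psi_\YY(x,y)=\sum_{W\in\YY,\ d_W(x,y)>4\theta}q_W(p_W(x),p_W(y)) \ .
\end{equation}
The sum is finite by (c). It is antisymmetric in $x$ and $y$, and
$\Psi_{\gamma\YY}(\gamma x,\gamma y)=\Psi_\YY(x,y)$ for all $\gamma\in\Gamma$.
The next lemma is modelled on the tripod lemmas in~\cite{HO,BBFS}.

\begin{lem}\label{l:tripod}
There is a universal constant $C_0$ such that, for all points $x,y,z$ of $\YY$,
$$
\vert\Psi_\YY(x,y)+\Psi_\YY(y,z)+\Psi_\YY(z,x)\vert\leq C_0L \ .
$$
\end{lem}
\begin{proof}
Consider the contribution of a single $W$ to the left hand side. For
$u\in p_W(x)$ and $v\in p_W(y)$, the contribution of $W$ to $\Psi_\YY(x,y)$ differs
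from $q_W(u,v)$ by at most $(4\theta+4)L$, whether or not $W$ occurs in the
sum~\eqref{eq:Psi}. By~\eqref{eq:q} the total contribution of $W$ is therefore at most
$(12\theta+13)L$ in absolute value. By antisymmetry it vanishes if two of the sets
$p_W(x)$, $p_W(y)$, $p_W(z)$ coincide. Call $W$ exceptional for the pair $x,y$ if
these three sets are distinct and $d_W(x,y)>4\theta$. It is enough to show that at
most two domains are exceptional for each of the three pairs.

Let $V\neq W$ be exceptional for $x,y$. As the three projections to $V$ are
distinct, \eqref{eq:exact} shows that at most one of the numbers $d_W(x,V)$,
$d_W(y,V)$, $d_W(z,V)$ exceeds $\theta$. One of the first two does, because
$d_W(x,y)>2\theta$. Let $e(W)\in\{x,y\}$ be the corresponding point. The other point
of the pair has $d_W$-distance at most $2\theta$ from $z$. Since
$d_W(x,y)>4\theta$, this is not true of both $x$ and $y$, and so $e(W)$ does not
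depend on $V$. Now~\eqref{eq:exact} gives $p_V(e(W))=p_V(W)$, whence
$d_V(e(W),W)\leq\theta$ and $e(V)\neq e(W)$. Thus $e$ is an injective map from the
set of exceptional domains to $\{x,y\}$.
\end{proof}

By a \emph{covering} of the orbit $\Gamma Y$ we mean a finite $\Gamma$-set $I$ together
with non-empty families $\YY_i\subset\Gamma Y$, $i\in I$, such that
$\gamma\YY_i=\YY_{\gamma i}$ and each $\YY_i$ consists of pairwise overlapping
domains. Coverings always exist. Indeed, by~\cite[Proposition~5.8]{BBF1} there is a
subgroup $\Gamma'\subset\Gamma$ of finite index such that any two distinct domains in
the same $\Gamma'$-orbit overlap, and we can take $I=\Gamma/\Gamma'$ and
$\YY_{\gamma\Gamma'}=\gamma\Gamma'Y$.

\begin{prop}\label{p:step}
Let $Y$, $\psi$ and $L$ be as in Lemma~\ref{l:local}, and let $(\YY_i)_{i\in I}$ be a
covering of $\Gamma Y$. Then there is an $E\in Q(\Gamma)$ with
$D(E)\leq 4C_0L\vert I\vert$ which agrees with $\psi$ on $\Gamma_Y$, and vanishes on
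$\Gamma_Z$ for every domain $Z$ containing no translate of $Y$.
\end{prop}
\begin{proof}
Write $\Psi_i=\Psi_{\YY_i}$, choose a point $x_i$ of each $\YY_i$, and put
$$
E_0(\gamma)=\sum_{i\in I}\Psi_i(x_i,\gamma x_{\gamma^{-1}i}) \ .
$$
Lemma~\ref{l:tripod}, applied to $x_i$, $\gamma x_{\gamma^{-1}i}$ and
$\gamma\gamma'x_{(\gamma\gamma')^{-1}i}$, shows that $E_0$ is a quasimorphism of defect
at most $C_0L\vert I\vert$. Let $j\geq 1$ be the number of indices $i$ with
$Y\in\YY_i$, and let $E$ be the homogenisation of $E_0/j$. To compute $E(f)$ we may
pass to a power and assume that $f$ acts trivially on $I$. Then
\begin{equation}\label{eq:E}
E(f)=\frac{1}{j}\sum_{i\in I}\ \lim_{k\to\infty}\frac{1}{k}\Psi_i(x_i,f^kx_i) \ ,
\end{equation}
and by Lemma~\ref{l:tripod} each limit exists and is independent of $x_i$.

Suppose that $f\in\Gamma_Y$ and $Y\in\YY_i$. Take $x_i=(Y,u)$. Then
$f^kx_i=(Y,f^ku)$, and only $W=Y$ can occur in~\eqref{eq:Psi}. The $i$-th limit is
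therefore $\psi(f)$ by Lemma~\ref{l:local}.

Next suppose that $f\in\Gamma_Z$ and that $Z$ contains no member of $\YY_i$. We claim
that the $i$-th limit is zero. Let $A$ be a finite set of curves consisting of the
boundary curves of $Z$ and of a filling system in each component of
$F\setminus Z$ which is not an annulus or a pair of pants. Then $f$ fixes every curve
in $A$, and every domain not contained in $Z$ is cut by some curve in $A$. For
$W\in\YY_i$ put
$$
\mu(W)=\max\{\diam(p_W(x_i)\cup\pi_W(a)) \ \vert \ a\in A \text{ cuts } W\} \ .
$$
By (c), we have $\mu(W)>2\theta$ for only finitely many $W$. Equivariance and the
triangle inequality give
$$
d_W(x_i,f^kx_i)\leq\mu(W)+\mu(f^{-k}W) \ .
$$
If $W$ occurs in the sum defining $\Psi_i(x_i,f^kx_i)$, then the larger of the two
numbers on the right exceeds $2\theta$, and by~\eqref{eq:q} the term of $W$ is at most
$3L$ times that number. Hence
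$$
\vert\Psi_i(x_i,f^kx_i)\vert\leq 6L\sum_{\mu(W)>2\theta}\mu(W)
$$
for all $k$, which proves the claim.

By~\eqref{eq:E}, the claim shows that $E$ vanishes on $\Gamma_Z$ if $Z$ contains no
translate of $Y$. The only translate of $Y$ contained in $Y$ is $Y$ itself, so the
claim also applies with $Z=Y$ to all $i$ with $Y\notin\YY_i$. Thus $E=\psi$ on
$\Gamma_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume that no $S_i$ equals $F$. By hypothesis $\varphi$ extends uniquely to a
conjugation-invariant function on the union of all conjugates of the $\Gamma_{S_i}$.
There are finitely many $\Gamma$-orbits of domains having a representative inside
some $S_i$. Choose such representatives $Y_1,\ldots,Y_r$, listing the annuli first
and the other domains in order of increasing complexity. If $Y_l$ contains a
translate of $Y_j$ and $j\neq l$, then $j<l$.

Starting with $\Phi_0=0$, we construct $\Phi_l\in Q(\Gamma)$ agreeing with $\varphi$ on
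$\Gamma_{Y_1},\ldots,\Gamma_{Y_l}$. Suppose that $\Phi_{l-1}$ has been found. It agrees
with $\varphi$ on all conjugates of $\Gamma_{Y_1},\ldots,\Gamma_{Y_{l-1}}$, and so on
$\Gamma_Z$ for every domain $Z\subset Y_l$ different from $Y_l$. Therefore
\begin{equation}\label{eq:psi}
\psi_l=(\varphi-\Phi_{l-1})\vert_{\Gamma_{Y_l}}
\end{equation}
lies in $Q^0(Y_l)$. Let $E_l$ be its extension given by Proposition~\ref{p:step}. This
vanishes on $\Gamma_{Y_j}$ for $j<l$, so $\Phi_l=\Phi_{l-1}+E_l$ has the required
property. As each $S_i$ is a translate of some $Y_l$, the quasimorphism $\Phi=\Phi_r$
extends $\varphi$.

If $Y_l$ is an annulus, then $E_1,\ldots,E_{l-1}$ vanish on $\Gamma_{Y_l}$, and the
constant $L$ for $\psi_l$ is at most $N(\varphi)$. Otherwise it is at most
$C_{Y_l}(N(\varphi)+D(\Phi_{l-1}))$. This gives~\eqref{eq:main} by induction.
\end{proof}

The proof also describes the space of all homogeneous quasimorphisms.

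\begin{cor}\label{c:sum}
Let $Y_1,\ldots,Y_r=F$ represent all the $\Gamma$-orbits of domains, ordered as above,
and let $Q_l\subset Q(\Gamma)$ be the subspace vanishing on
$\Gamma_{Y_1},\ldots,\Gamma_{Y_l}$. Restriction induces isomorphisms
$Q_{l-1}/Q_l\cong Q^0(Y_l)$, so that
$$
Q(\Gamma)\cong Q^0(Y_1)\oplus\dots\oplus Q^0(Y_r) \ .
$$
\end{cor}
\begin{proof}
The restriction maps $Q_{l-1}$ to $Q^0(Y_l)$ with kernel $Q_l$. It is onto by
Proposition~\ref{p:step} if $l<r$, and by definition if $l=r$.
\end{proof}

For the standard subsurfaces the obstruction in Theorem~\ref{t:main} disappears.

\begin{lem}\label{l:fusion}
Suppose that either
\begin{itemize}
\item[(i)] $S$ has genus $h\geq 1$ and one boundary component, and $F$ is closed of
genus $g\geq 2h$, or
\item[(ii)] $S$ is a disk with $k\geq 3$ punctures, and $F$ has $n>2k$ punctures.
\end{itemize}
If $f,f'\in\Gamma_S$ are conjugate in $\Gamma$, then $\varphi(f)=\varphi(f')$ for all
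$\varphi\in Q(\Gamma_S)$.
\end{lem}
\begin{proof}
Let $f'=\gamma f\gamma^{-1}$. After passing to a power, $f$ is a product of commuting
factors, each supported either in a pseudo-Anosov component of $f$ or in an annulus
around a curve of its canonical reduction system. All these domains lie in $S$. Their
images under $\gamma$ are the corresponding domains for $f'$, so they lie in $S$ as
well. By additivity we may therefore assume that $f\in\Gamma_Y$ for a domain $Y$ such
that both $Y$ and $\gamma Y$ lie in the interior of $S$. We show that $f$ and $f'$ are
then conjugate in $\Gamma_S$.

The only translate of the curve $\partial S$ contained in $S$ is $\partial S$. Hence, if
$Y$ or $\gamma Y$ is the annulus around $\partial S$, then both are, and $f=f'$.
Otherwise the component of $F\setminus Y$ containing $F\setminus S$ is the only one of
genus at least $h$ in case (i), and the only one with more than $k$ punctures in case
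(ii). The same holds for $\gamma Y$. Thus $F\setminus S$ and $\gamma(F\setminus S)$ lie in
the same component $U$ of $F\setminus\gamma Y$. They are homeomorphic, and each is
bounded by a single curve, so by the classification of surfaces there is a
homeomorphism $\delta$ supported in $U$ with $\delta\gamma(S)=S$. We may assume that
$\delta\gamma$ is the identity on $\partial S$. Its restriction to $S$ defines an element
of $\Gamma_S$ which agrees with $\gamma$ on $Y$, and so conjugates $f$ to $f'$.
\end{proof}

The defect of an extension has to grow with the size of $F$. Suppose that $S$ has $m$
disjoint translates $\gamma_iS$. Then $f\mapsto\prod_i\gamma_if\gamma_i^{-1}$ is a
homomorphism $\Gamma_S\to\Gamma$, under which any $\Phi\in Q(\Gamma)$ pulls back to
$m\,\Phi\vert_{\Gamma_S}$. Hence
\begin{equation}\label{eq:pack}
D(\Phi\vert_{\Gamma_S})\leq\frac{1}{m}D(\Phi) \ ,
\end{equation}
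as observed by Burago--Ivanov--Polterovich~\cite{BIP} and Kotschick~\cite{K}. For braid
groups, the next theorem shows that the linear growth forced by~\eqref{eq:pack} can be
achieved for every quasimorphism. We denote the standard generators of the braid group
$B_k$ by $\sigma_i$.

\begin{thm}\label{t:linear}
For every $k\geq 3$ there is a constant $C_k$ with the following property. Let $F$ be a
surface of any genus with $n>2k$ punctures, and let $S\subset F$ be a disk with $k$
punctures, so that $\Gamma_S=B_k$. Then every $\varphi\in Q(B_k)$ has an extension
$\Phi\in Q(\Gamma)$ with
\begin{equation}\label{eq:linear}
D(\Phi)\leq C_k\,n\,\bigl(D(\varphi)+\vert\varphi(\sigma_1)\vert\bigr) \ .
\end{equation}
\end{thm}
\begin{proof}
We first construct, for every domain $Y\subset S$, a covering of $\Gamma Y$ indexed by the
set $I$ of punctures. Each $W\in\Gamma Y$ has exactly one complementary component with
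more than $k$ punctures. The complement of that component is a disk
$\widehat W\supset W$. The number of punctures in $\widehat W$ lies between $2$ and $k$,
and is the same for all $W\in\Gamma Y$. For $i\in I$ put
$$
\YY_i=\{W\in\Gamma Y \ \vert \ i\in\widehat W\} \ .
$$
These families are non-empty and are permuted by $\Gamma$ as required. Suppose that
$V,W\in\YY_i$ and that $\partial W$ does not cut $V$. We have to show that $V=W$. We can
make $V$ disjoint from $\partial W$. The disks $\widehat V$ and $\widehat W$ then have
disjoint boundaries. They both contain $i$, and they do not cover $F$ because $n>2k$, so
one contains the other. As they have the same number of punctures, they are isotopic.
If $Y$ is an annulus this means that $V=W$. Otherwise $V$ is disjoint from $\partial W$
and adjacent to $\partial\widehat W$ from the inside, so $V\subset W$. Again $V=W$, since
$V$ is a translate of $W$.

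By Lemma~\ref{l:fusion} we can now run the proof of Theorem~\ref{t:main} for the single
domain $S$, using these coverings. The number $r$ of steps and the constants $C_{Y_l}$
are bounded in terms of $k$. At an annular step we have $D(E_l)\leq 4C_0\,n\,N(\varphi)$.
At any other step we apply~\eqref{eq:pack} with $m=\lfloor n/k\rfloor\geq n/2k$ to the
quasimorphism $\Phi_{l-1}$ in~\eqref{eq:psi}, and obtain
$$
\frac{D(E_l)}{n}\leq 4C_0C_{Y_l}D(\psi_l)\leq
4C_0C_{Y_l}\Bigl(N(\varphi)+2k\,\frac{D(\Phi_{l-1})}{n}\Bigr) \ .
$$
By induction, $D(\Phi)/n$ is at most $N(\varphi)$ times a constant depending only on $k$.
Finally, $B_k$ has finitely many conjugacy classes of Dehn twists. Writing a
representative of each as a word in the $\sigma_i$, which are all conjugate, we bound
$N(\varphi)$ by such a constant times $D(\varphi)+\vert\varphi(\sigma_1)\vert$.
\end{proof}

\begin{rem}\label{r:open}
For a closed surface of genus $g$, the covering obtained from~\cite{BBF1} has at least
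exponentially many members. We do not know whether every homogeneous quasimorphism on
$\Gamma^1_h$ has extensions to $\Gamma_g$ with defect $O(g)$. Our arguments do not
determine the exact stable commutator length of a Dehn twist either.
\end{rem}

\section{Bounded cohomology and commutator lengths}

We now translate Theorems~\ref{t:main} and~\ref{t:linear} into statements about bounded
cohomology, always with real coefficients, and about commutator lengths.

For any group $G$, the kernel of $H^2_b(G)\to H^2(G)$ is naturally isomorphic to
$Q(G)/\operatorname{Hom}(G,\R)$. For $f\in[G,G]$ let $c_G(f)$ be the least number of
commutators with product $f$, and let $\Vert f\Vert_G=\lim_k c_G(f^k)/k$ be the stable
commutator length. This extends by homogeneity to elements with a power in $[G,G]$, and
is defined to be infinite for all other elements.

\begin{thm}\label{t:B}
{\rm (Bavard~\cite{B})}
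If $f$ has a power in $[G,G]$, then $\Vert f\Vert_G$ is the least number such that
$\vert\varphi(f)\vert\leq 2\Vert f\Vert_G\,D(\varphi)$ for all $\varphi\in Q(G)$.
\end{thm}

When $G=\Gamma_S$ is $\Gamma^1_h$ or $B_k$, we can subtract a homomorphism from any
$\varphi\in Q(G)$ so as to achieve
\begin{equation}\label{eq:normal}
N(\varphi)\leq C\,D(\varphi) \ ,
\end{equation}
with $C$ depending only on $G$. For $\Gamma_h^1$ with $h\geq 2$ there is nothing to
subtract, because the Abelianisation is finite and Theorem~\ref{t:B} applies to each of
the finitely many conjugacy classes of Dehn twists. For $B_k$, and so for
$\Gamma_1^1\cong B_3$, we subtract a multiple of the exponent sum to make
$\varphi(\sigma_1)=0$.

\begin{cor}\label{c:stable}
Let $h\geq 1$ and $g\geq 2h$.
\begin{itemize}
\item[(1)] The restriction $Q(\Gamma_g)\to Q(\Gamma_h^1)$ is surjective.
\item[(2)] If $h\geq 4$, then $H^2_b(\Gamma_g)\to H^2_b(\Gamma^1_h)$ is surjective.
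\item[(3)] There is a constant $C=C(g,h)$ such that for all $f\in[\Gamma_h^1,\Gamma_h^1]$
$$
\frac{1}{C}\,\Vert f\Vert_{\Gamma_h^1}\leq\Vert f\Vert_{\Gamma_g}\leq
\frac{1}{\lfloor g/h\rfloor}\,\Vert f\Vert_{\Gamma_h^1} \ .
$$
\end{itemize}
\end{cor}
\begin{proof}
The first statement follows from Theorem~\ref{t:main} and Lemma~\ref{l:fusion}. For
$h\geq 4$ the space $H^2(\Gamma_h^1)$ is one-dimensional, see~\cite{KS}, and is spanned
by the class of Meyer's signature cocycle~\cite{Meyer}. This cocycle is bounded and is
defined on $\Gamma_g$. After subtracting a multiple of it, any class in
$H^2_b(\Gamma_h^1)$ is represented by a homogeneous quasimorphism, so (2) follows from
(1). The lower bound in (3) follows from Theorem~\ref{t:B}, \eqref{eq:main}
and~\eqref{eq:normal}, and the upper bound from Theorem~\ref{t:B} and~\eqref{eq:pack}.
\end{proof}

\begin{rem}
The range in (1) is optimal. If $h<g<2h$, then the twists along curves cutting off
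subsurfaces of genus $h$ and $g-h$ both lie in $\Gamma_h^1$, and are conjugate in
$\Gamma_g$. No non-trivial powers of them are conjugate in $\Gamma_{2h}$, so
Theorem~\ref{t:main} provides a homogeneous quasimorphism on $\Gamma_{2h}$ which
distinguishes them. Its restriction to $\Gamma_h^1$ does not extend to $\Gamma_g$.
\end{rem}

\begin{rem}
Embedding $\Gamma_g^1$ in $\Gamma_{2g}$, we see that $Q(\Gamma^1_g)\to Q(\Gamma^1_h)$ is
surjective for all $g\geq h$. Hence every element of $Q(\Gamma_h^1)$ extends to a function
on the stable mapping class group which is a homogeneous quasimorphism on each
$\Gamma_g^1$. By contrast, the stable group itself has no non-zero homogeneous
quasimorphism~\cite{K}.
\end{rem}

\subsection{Braid groups and hyperelliptic mapping class groups}

Here Theorem~\ref{t:linear} gives the correct dependence on the ambient surface.

\begin{cor}\label{c:braid}
There is a constant $C$ depending only on $k\geq 3$ such that for all $n>2k$ and all
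$\beta\in[B_k,B_k]$
$$
\frac{1}{Cn}\,\Vert\beta\Vert_{B_k}\leq\Vert\beta\Vert_{B_n}\leq
\frac{1}{\lfloor n/k\rfloor}\,\Vert\beta\Vert_{B_k} \ .
$$
\end{cor}
\begin{proof}
Given $\varphi\in Q(B_k)$ with $\varphi(\sigma_1)=0$, extend it by
Theorem~\ref{t:linear} to the mapping class group of the sphere with $n$ punctures, and
pull the extension back to $B_n$. Theorem~\ref{t:B} then gives the lower bound. The
upper bound follows from~\eqref{eq:pack}, whose proof applies equally to $B_k\subset B_n$.
\end{proof}

Let $\Delta_g$ be the hyperelliptic mapping class group. For $g\geq k$ we map $B_k$ to
$\Delta_g$ by sending the $\sigma_i$ to the twists along a chain of curves invariant
under the hyperelliptic involution. For $\beta\in B_k$ put
$$
\nu(\beta)=\sup\{\vert\varphi(\beta)\vert \ \vert \ \varphi\in Q(B_k),\
D(\varphi)+\vert\varphi(\sigma_1)\vert\leq 1\} \ .
$$
This is at most the word length of $\beta$. By Theorem~\ref{t:B} it vanishes if and only
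if $\beta\in[B_k,B_k]$ and $\Vert\beta\Vert_{B_k}=0$.

\begin{cor}\label{c:hyper}
There is a constant $C$ depending only on $k\geq 3$ such that for all $g\geq k$ and all
$\beta\in B_k$
$$
\frac{\nu(\beta)}{Cg}\leq\Vert\beta\Vert_{\Delta_g}\leq\frac{C\,\nu(\beta)}{g} \ .
$$
\end{cor}
\begin{proof}
By Birman--Hilden~\cite{BH}, the group $\Delta_g$ has finite Abelianisation, and its
quotient by the hyperelliptic involution is the mapping class group $\Gamma$ of the
sphere with $n=2g+2$ punctures. The two groups therefore have the same homogeneous
quasimorphisms, with the same defects. The lower bound follows from
Theorems~\ref{t:linear} and~\ref{t:B}.

For the upper bound let $\Phi\in Q(\Gamma)$. The element $\sigma_1\cdots\sigma_{n-1}$ has
finite order in $\Gamma$, and is conjugate to
$(\sigma_1\sigma_3\cdots)(\sigma_2\sigma_4\cdots)$. Each bracket is a product of
commuting conjugates of $\sigma_1$, so
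$(n-1)\vert\Phi(\sigma_1)\vert\leq D(\Phi)$; compare~\cite{K,CMS}. Together
with~\eqref{eq:pack} this gives
$$
\vert\Phi(\beta)\vert\leq
\nu(\beta)\Bigl(\frac{1}{\lfloor n/k\rfloor}+\frac{1}{n-1}\Bigr)D(\Phi) \ ,
$$
and we apply Theorem~\ref{t:B} once more.
\end{proof}

\subsection{Torelli groups}

In the Torelli group ${\mathcal T}_g\subset\Gamma_g$, the lower bound obtained
in~\cite{EK} for the stable commutator length of a separating twist is $1/(6g-6)$.
Lemma~\ref{l:tripod} shows that here the stable commutator length does not decay at all.

\begin{cor}\label{c:T}
There is a universal constant $\varepsilon>0$ such that
$\Vert t_a\Vert_{{\mathcal T}_g}\geq\varepsilon$ for all $g\geq 2$ and all separating
curves $a$.
\end{cor}
\begin{proof}
Two disjoint non-isotopic separating curves cut the surface into three pieces of
positive genus, and so induce different splittings of the homology. Therefore, if $Y$ is
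the annulus around $a$, the family $\YY={\mathcal T}_gY$ is pairwise overlapping. Take
$\psi(t_a)=1$ in Lemma~\ref{l:local}, and $x=(Y,u)$. By Lemma~\ref{l:tripod}, the function
$\gamma\mapsto\Psi_\YY(x,\gamma x)$ is a quasimorphism on ${\mathcal T}_g$ of defect at
most $C_0$. Its homogenisation takes the value $1$ on $t_a$, so Theorem~\ref{t:B} gives the
claim with $\varepsilon=1/(8C_0)$.
\end{proof}

\end{document}
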